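\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Finding All Shortest Paths with $O(n^2\log\log n)$ Linear Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\em linear query} to an edge-weighted graph asks for the sign of a linear combination of the weights. We show that a randomized algorithm can find shortest paths between all pairs of $n$ vertices, for arbitrary real weights and with high probability, using $O(n^2\log\log n)$ linear queries. This is optimal up to the factor $\log\log n$. If no error is allowed, $O(n^2\sqrt{\log n\log\log n})$ queries suffice in expectation. The previous bound was $O(n^2\log^2 n)$.

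In particular, the $\Omega(n^2\log n)$ lower bound that Yao, Avis and Rivest proposed in 1977 is false for randomized decision trees.
\end{abstract}

\section{Introduction}
The weights on the edges of a graph determine its geodesics. This paper asks how much we must learn about the weights in order to name a geodesic between every two vertices. The classical setting for this question is the {\em linear decision tree}. The graph is known and the weight function $w$ is hidden. At each step we choose real coefficients $\lambda_e$ and are told the sign of
\[\sum_e \lambda_e w(e).\]
Only these {\em linear queries} are counted. Every algorithm that handles the weights by adding, subtracting and comparing them is of this kind.

Counting the possible answers gives a lower bound. Cizma and Linial \cite{CL} show that $2^{\Theta(n^2)}$ path systems on $n$ vertices arise as the unique geodesics of some weight function. Hence $\Omega(n^2)$ queries are needed, even with randomness and bounded error, and this count yields nothing more. Whether the information bound is close to the truth is a different matter, since few possible answers need not mean few queries. We show that for randomized trees it is very close.

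\subsection{Main Results and some Background}
The {\em cost} of a randomized algorithm is its expected number of queries on the worst input.

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph on $n$ vertices with real edge weights and no negative cycle. Shortest paths between all pairs of vertices can be found
\begin{enumerate}
\item at cost $O(n^2\log\log n)$, with error probability $O(n^{-4})$;
\item at cost $O(n^2\sqrt{\log n\log\log n})$, with no error.
\end{enumerate}
The same bounds hold for the min-plus product of two $n\times n$ matrices, and for deciding membership in the metric cone $\mathrm{MET}_n$.
\end{theorem}

Fredman \cite{Fr1} showed that $O(n^{5/2})$ queries suffice. Yao, Avis and Rivest \cite{YAR} then announced a lower bound of $\Omega(n^2\log n)$, based on counting faces (see also \cite{YR}). Graham, Yao and Yao \cite{GYY} showed that this approach cannot work, because the metric cone has only $2^{O(n^2)}$ faces. The constant in that exponent is improved in \cite{CL}. This left open whether the lower bound itself is true. The best earlier upper bound known to us, with or without randomness, is $O(n^2\log^2 n)$. It follows from the work of Kane, Lovett and Moran \cite{KLM}, and it is deterministic. We do not improve the deterministic bound. Nor do we say anything about running time, for which see \cite{FPS} and the references there.

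There is a natural barrier at $n^2\log n$. This is the cost of sorting the weights. It is also a lower bound for any method that decides all comparisons between two-edge paths with the same ends, since such a method can sort $\Omega(n)$ lists of length $\Omega(n)$. We therefore first reduce the problem to a number of comparisons that is almost linear in the number of variables. We then decide these comparisons without sorting, by means of the following theorem on {\em point location}.

\begin{theorem}\label{thm:locate}
Let $M\ge 2d$, and let $h_1,\dots,h_M$ be linear forms on $\R^d$ with integer coefficients of absolute value at most $M$. For an unknown $x\in\R^d$, the signs of all the $h_t(x)$ can be found
\begin{enumerate}
\item at cost $O\big(d\log\frac Md\,(\log\frac Md+\log\log M)\big)$, with error probability at most $M^{-5}$;
\item at cost $O\big(d\log\frac Md\,\log M\big)$, with no error.
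\end{enumerate}
\end{theorem}

For $M=d(\log d)^{O(1)}$ the first bound is $O(d(\log\log d)^2)$. In this range the bounds stated in \cite{KLM} and by Hopkins, Kane, Lovett and Mahajan \cite{HKLM} are $O(d\log^2 d)$ and $O(d\log^3 d)$. The second bound also follows by stopping the algorithm of \cite{KLM} early. We include it because our proof gives it at no extra effort.

The closest precedent is the work of Goddard, Kenyon, King and Schulman \cite{GKKS}. They attain the information bound, by random sampling, for two problems in which single variables are compared: local sorting and set maxima. Lemmas \ref{lem:local}, \ref{lem:sparsify}, \ref{lem:cover} and \ref{lem:leading} build on their use of sampled thresholds, and on the sampling method of Clarkson and Shor \cite{CS}. The scheme of measuring a sample of forms, inferring the signs of many others, and repeating comes from \cite{KLM,HKLM}. Other borrowed tools are credited where they appear.

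Section \ref{sec:reduction} derives Theorem \ref{thm:main} from Theorem \ref{thm:locate}, which is proved in Sections \ref{sec:basis} and \ref{sec:locate}. The idea of that proof is as follows. If the numbers $|h_t(x)|$ are all comparable, then $O(\log\log M)$ randomly rounded bits of $O(d)$ of them predict most of the signs. But real inputs can have $d$ widely separated orders of magnitude, and ranking these costs $d\log d$. We find instead a basis in which many forms are evaluated with limited cancellation. It then suffices to relate the magnitudes of two basis elements only when they contribute comparably to the same form.

\section{Samples and Tests}
Logarithms are to base $2$, and $\log\log m$ is always taken to be at least $1$. If an unknown number lies $k$ places from a specified end of a sorted list, {\em doubling search} locates it with $O(\log(2+k))$ comparisons. By concavity, at most $m$ such searches with $\E\sum k\le Dm$ cost $O(m\log(2+D))$ in total.

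A {\em $q$-sample} of an $m$-element set is a uniformly random subset of size $\lceil qm\rceil$.

\begin{observation}\label{obs:sample}
Fix a list of distinct elements of a set, and let $R$ be a $q$-sample of the set. Let $X$ be the length of the longest initial segment of the list that avoids $R$. Then $\Pr[X\ge k]\le(1-q)^k$. Hence $\E X\le 1/q$ and $\E X^2\le 2/q^2$.
\end{observation}

Suppose that each of $m$ {\em items} $e$ has an unknown real {\em key} $u_e$. A {\em test} $(e,f,c)$ asks for the sign of $u_e-u_f-c$. A test with $c=0$ is a {\em comparison}. For comparisons, the next lemma is the local sorting theorem of \cite{GKKS}.

\begin{lemma}\label{lem:local}
Let $D\ge2$ be an integer. The outcomes of any $Dm$ prescribed tests can be found, with no error, using $O(m\log D)$ tests in expectation. If all prescribed tests are comparisons, then only comparisons are used.
\end{lemma}
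\begin{proof}
If $m\le100$, use a binary search for every pair of items. Otherwise, partition the tests into at most $2m$ {\em left groups}, each consisting of at most $D$ tests with the same $e$. Partition them likewise into {\em right groups} with the same $f$. Call $u_f+c$ the {\em value} of the test $(e,f,c)$.

Let $R$ be a $\frac1{100}$-sample of the items. The {\em landmarks} of a left group are the values of its tests with $f\in R$. The landmarks of a right group are the numbers $z-c$, where $(e,f,c)$ is in the group and $z$ is a landmark of the left group of this test. Every landmark is the key of an item of $R$ plus a known constant. So ordering the landmarks in all groups amounts to at most $4mD^4\le D^{13}|R|$ tests on $R$, which we decide recursively. Then we locate the common key of each group among its landmarks by binary search.

A test is now decided if a landmark of its left group lies weakly between its value and $u_e$. In a given left group, list the items $f$ that have a value $\ge u_e$, ordered by their least such value. Only those that precede the first item of $R$ can have an undecided test with value $\ge u_e$. The same holds on the other side of $u_e$. By Observation \ref{obs:sample}, the undecided tests of the group involve at most $200$ items $f$ in expectation, and one binary search for each of them decides these tests.

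The cost thus satisfies $F(m,D)\le O(m\log D)+F(\lceil m/100\rceil,D^{13})$. Since $13\lceil m/100\rceil\le m/2$, the claim follows by induction on $m$.
\end{proof}

\section{From Shortest Paths to Point Location}\label{sec:reduction}
Let $(a_{ik})$ and $(b_{kj})$ be $n\times n$ matrices over $\R\cup\{\infty\}$ whose infinite entries are known. The {\em weight} of a triple $\tau=(i,k,j)$ is $w(\tau)=a_{ik}+b_{kj}$. To compute the {\em min-plus product} is to find, for every $(i,j)$, a triple $(i,k,j)$ of least weight. A {\em candidate set} is a set of triples of finite weight that contains such a minimizer for every $(i,j)$ whose minimum is finite.

The following lemma shrinks a candidate set, using point location on only a small fraction of the entries.

\begin{lemma}\label{lem:sparsify}
Let $T$ be a known candidate set with $|T|\le Dn^2$, where $D$ is a positive integer, and let $0<q\le1$. A candidate set of expected size at most $6n^2/q$ can be found using $O(n^2\log\frac2q)$ queries in expectation, together with three calls to point location. Each call involves at most $2D^2n^2$ forms in at most $3n\lceil qn\rceil$ variables, with integer coefficients of absolute value at most $10$.
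\end{lemma}
\begin{proof}
Partition $T$ into at most $2n^2$ {\em $ij$-groups}, each consisting of at most $D$ triples with the same $(i,j)$. Define $ik$-groups and $kj$-groups in the same way. Let $K$ and $J$ be independent $q$-samples of $[n]$. The variables in the three calls are the $a_{ik}$ with $k\in K$, and the $b_{kj}$ with $k\in K$ or $j\in J$.

{\em Step 1.} In every $ij$-group, sort the triples with $k\in K$ by weight. All these pairwise comparisons together form the first call. Let $c(\tau)$ be the least of these weights in the group of $\tau$, or $\infty$ if there is none. Say that $\tau$ is {\em improving} if $w(\tau)<c(\tau)$. By Observation \ref{obs:sample}, the expected number of improving triples is at most $2n^2/q$.

{\em Step 2.} Put $p(\tau)=c(\tau)-b_{kj}$, so that $\tau$ is improving if and only if $p(\tau)>a_{ik}$. In every $ik$-group, sort the numbers $p(\tau)$ with $j\in J$. This is the second call. By doubling search from the top, find the largest of them that is $\le a_{ik}$. The entries above it belong to improving triples. Denote the number found in the $ik$-group of $\tau$ by $\ell(\tau)$, with $\ell(\tau)=-\infty$ if there is none.

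Say that $\tau$ is a {\em suspect} if $p(\tau)>\ell(\tau)$. Every improving triple is a suspect. To count the others, fix $K$ and list the non-improving triples of an $ik$-group by decreasing $p$. They have distinct indices $j$, and the suspects among them precede the first one with $j\in J$. So the expected total number of suspects is at most $4n^2/q$.

{\em Step 3.} A triple is a suspect if and only if $c(\tau)-\ell(\tau)>b_{kj}$. The left side is either known to be $\infty$, or is a signed sum of five of our variables. Sort these numbers in every $kj$-group, which is the third call. A doubling search from the top for $b_{kj}$ now identifies the suspects in the group.

Output the suspects, together with one triple attaining $c$ in every $ij$-group in which $c$ is finite. A minimizer in $T$ is either improving or has weight $c(\tau)$, so this is a candidate set. The doubling searches cost $O(n^2\log\frac2q)$.
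\end{proof}

We can now deduce the main theorem from Theorem \ref{thm:locate}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n$ is large. We begin with the min-plus product, and suppose for the moment that point location always returns the true signs. In the calls made by Lemma \ref{lem:sparsify} we take $d=3n\lceil qn\rceil$ and $M=6D^2n^2$, padding with repeated forms.

First apply the lemma to all triples of finite weight, with $D=n$ and $q=1/\log^2n$. The calls cost $O(qn^2\log^2n)=O(n^2)$, and the other queries cost $O(n^2\log\log n)$. Repeat until the output has at most $12n^2\log^2n$ triples, which takes at most two attempts in expectation.

Apply the lemma again to this output, with $D=\lceil12\log^2n\rceil$ and a value $q\ge1/\log n$ to be chosen. Then find the minima in the resulting candidate set directly, at cost $O(n^2/q)$. This time $\log(M/d)=O(\log\log n)$. The total cost is therefore
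\[O\big(n^2\log\log n+\lambda qn^2+n^2/q\big),\]
where $\lambda=(\log\log n)^2$ if we use part 1 of Theorem \ref{thm:locate}, and $\lambda=\log n\log\log n$ if we use part 2. Take $q=\lambda^{-1/2}$.

In the first case, the actual run differs from the one just analyzed with probability $O(n^{-10})$. We abandon a run and start afresh if it meets an inconsistency or exceeds four times the above bound. This gives cost $O(n^2\log\log n)$ and error probability $O(n^{-10})$.

Membership in $\mathrm{MET}_n$ is decided by computing the min-plus square of the given matrix and making $O(n^2)$ more queries.

For shortest paths we use the standard recursion for the closure of a matrix over a semiring \cite[Section 5.9]{AHU}. When $n$ is a power of two, it reduces the problem to two instances on $n/2$ vertices and $O(1)$ min-plus products and entrywise minima of matrices of order $n/2$. Every finite entry that occurs is the weight of a known walk, so a linear query on these entries is a linear query on the edge weights. Once an instance has at most $\sqrt n$ vertices we use the Floyd--Warshall algorithm, at a total cost of $O(n^2)$. The bounds for successive levels of the recursion decrease geometrically. There are $O(\sqrt n)$ products, each of order at least $\sqrt n/2$, so the error probability is $O(n^{-4})$. Erasing cycles turns the shortest walks into shortest paths.
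\end{proof}

\section{Finding a Basis without Sorting}\label{sec:basis}
In this section $E$ is a set of $m$ items with distinct keys, and only comparisons are used. The {\em lightest basis} of a matroid on $E$ consists of the items that are not spanned by items with smaller keys. We need the following tool.

\begin{proposition}\label{prop:basis}
The lightest basis of a known matroid on $E$ can be found, with no error, at cost $O(m\log\log m)$.
\end{proposition}

The proof rests on the fact that there are only $2^m$ possible answers, which allows us to prepare for all of them at once. We may assume that $m$ is large. Let $K=\lceil\log m\rceil$, take a $\frac1K$-sample $R$ of $E$, and sort it at cost $O(m)$. The {\em bucket} of an item $e$ is
\[\beta(e)=|\{g\in R: u_g\le u_e\}|.\]
One comparison tells whether $\beta(e)\ge i$. We cannot afford to find all the buckets, so we confine each $\beta(e)$ to a {\em dyadic interval} $I_e=\{j2^k,\dots,(j+1)2^k-1\}$. We call $k\in\{0,\dots,K\}$ the {\em height} $\hgt(e)$. A map $\theta:E\to\mathbb Z$ {\em hits} $e$ if $\theta(e)\in I_e$ and $\hgt(e)>0$.

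The first lemma combines Fredman's weighted search \cite{Fr2} with multiplicative weights \cite{LW}.

\begin{lemma}\label{lem:threshold}
Let $\Theta$ be a nonempty finite family of maps $E\to\mathbb Z$, and let $s\ge1$ be an integer. With $O(m(s+\log\log m))$ comparisons we can find dyadic intervals $I_e\ni\beta(e)$ such that every $\theta\in\Theta$ hits at most $(m+\log|\Theta|)/s$ items.
\end{lemma}
\begin{proof}
Give every map weight $1$, and treat the items in turn. For the item $e$, start with $J=\{0,\dots,|R|\}$ and repeat the following $s$ times. Let $i$ be a weighted median of the values $\theta(e)$ that lie in $J$, stopping early if there are none, and compare $\beta(e)$ with $i$. If they are equal, put $I_e=\{i\}$ and pass to the next item. Otherwise replace $J$ by its part strictly on the appropriate side of $i$.

If equality never occurs, the maps with $\theta(e)\in J$ end up with at most a $2^{-s}$ fraction of the total weight. Multiply their weights by $2^s$, which at most doubles the total. Split $J$ into $O(\log m)$ dyadic intervals, and find by binary search the one, $I_e$, that contains $\beta(e)$.

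A map that hits $k$ items has final weight at least $2^{sk}$, while the total weight is at most $2^m|\Theta|$.
\end{proof}

We pass from thresholds to pairs of items. A pair is {\em undetermined} if both of its orders are consistent with the answers so far.

\begin{lemma}\label{lem:matching}
Fix $0<\epsilon<1$, and let $\mathcal F$ be a family of at most $4^m$ matchings on $E$. At cost $O(m\log\log m)$ we can ensure that every matching in $\mathcal F$ has at most $\epsilon m$ undetermined edges.
\end{lemma}
\begin{proof}
Put $\gamma=\epsilon/4$ and $r=\lceil\ln(2K)/(\gamma\ln(1+\gamma))\rceil=O(\log\log m)$.

Consider a graph $\Gamma$ on $E$ and any assignment of heights. Let $C(e)$ be the component of $e$ in the subgraph induced by the items of height at most $\hgt(e)$. If $C(e)$ meets $C(f)$ and $\hgt(f)\le\hgt(e)$, then $C(f)\subseteq C(e)$. So any two of these sets are nested or disjoint. Call $e$ and $C(e)$ {\em large} if $|C(e)|\ge K$, and {\em small} otherwise. There are at most $m/K$ minimal large sets.

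We define a family $\Theta$ as follows. Let $\Gamma$ be any union of at most $r$ submatchings of members of $\mathcal F$. Assign arbitrary heights, and label every minimal large set by an arbitrary bucket. For large $e$, let $\theta(e)$ be the label of the first minimal large set contained in $C(e)$, in some fixed order. For small $e$ let $\theta(e)=0$. Counting the choices gives
\[\log|\Theta|\le3mr+m\log(K+1)+\tfrac mK\log(m+1)=O(m\log\log m).\]
Apply Lemma \ref{lem:threshold} with $s=O(\log\log m)$, so that every map hits at most $\epsilon m/2$ items. From now on the heights are those of the resulting intervals.

Call a pair $ef$ {\em open} if $I_e$ meets $I_f$ and they are not both singletons. Its {\em top} is the end of greater height, with ties broken in a fixed way. We claim:
\begin{quote}
$(*)$ If $\Gamma$ is a union of at most $r$ submatchings of members of $\mathcal F$ and all its edges are open, then at most $\epsilon m/2$ items of positive height are large.
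\end{quote}
Indeed, a dyadic interval that meets $I_e$ and is no longer than $I_e$ lies inside it. Following paths from $e$, we get $I_f\subseteq I_e$ for all $f\in C(e)$. Label every minimal large set by the true bucket of one of its members. The resulting map is in $\Theta$, and it hits every large item of positive height. This proves $(*)$.

We now build such a graph, making no comparisons. The {\em clusters} of $\Gamma$ are the maximal small sets, and they are disjoint. An open pair {\em escapes} if its top $e$ is small and its other end is outside the cluster that contains $C(e)$. Start with the empty graph. As long as some matching in $\mathcal F$ has at least $2\gamma m$ escaping edges, add these edges to $\Gamma$.

Let $A$ be the set of tops of the edges added in one step, and let $e\in A$. Every member of $A\cap C(e)$ is matched to its own item outside $C(e)$, of height at most $\hgt(e)$. So $C(e)$ gains at least $|A\cap C(e)|$ items. At most $\gamma m$ items $e\in A$ have $|A\cap C(e)|<\gamma|C(e)|$, as we see by summing over the maximal such sets. Hence at least $\gamma m$ small items have their sets grow by a factor of at least $1+\gamma$. No set shrinks, so
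\[\sum_e\ln\min\{|C(e)|,2K\}\]
increases by at least $\gamma m\ln(1+\gamma)$. The process therefore stops within $r$ steps.

Finally, sort every cluster of the last graph, and every set $\{e:I_e=\{i\}\}$. By Observation \ref{obs:sample}, the expected number of items that share a bucket with a given item is $O(K)$. So this costs $O(m\log K)$. An undetermined pair is now open, and it either escapes or has a large top. A matching in $\mathcal F$ has at most $\epsilon m/2$ edges of each kind, by the stopping rule and by $(*)$.
\end{proof}

Let $H$ be a known bipartite graph with sides $B$ and $E\setminus B$. An edge $bt$ with $b\in B$ is {\em inverted} if $u_b>u_t$. A {\em cover} is a set of items that meets every inverted edge.

\begin{lemma}\label{lem:cover}
Fix $\epsilon>0$. If there is a cover of size at most $2\epsilon m$, then a cover of size at most $5\epsilon m$ can be found at cost $O(m\log\log m)$.
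\end{lemma}
\begin{proof}
Fix, for the analysis, a cover $F_0$ with $|F_0|\le2\epsilon m$, and let $H_0=H-F_0$. Use a fresh sample $R$. For $b\in B\setminus F_0$, let $\theta(b)$ be the least bucket of an $H_0$-neighbor of $b$ in $R$, or $|R|+1$ if there is none. Then $\beta(b)<\theta(b)$. Call an edge $bt$ of $H_0$ {\em exceptional} if $\beta(t)<\theta(b)$. In that case $t$ is lighter than all sampled $H_0$-neighbors of $b$. By Observation \ref{obs:sample}, with probability at least $\frac12$ there are at most $2Km$ exceptional edges.

For $t\notin B\cup F_0$, let $k_t$ be the number of exceptional edges at $t$. Let $\theta(t)$ be the $(k_t+1)$-st largest of the numbers $\theta(b)$ over its $H_0$-neighbors, or $0$ if there is no such number. Put $\theta=0$ on $F_0$. Every non-exceptional edge of $H_0$ satisfies
\[\beta(b)<\theta(b)\le\theta(t)\le\beta(t).\]
If $\theta$ hits neither of its ends, then $I_b$ lies entirely below $I_t$.

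Given the sorted sample, $\theta$ is determined by $F_0$ and the numbers $k_t$. Let $\Theta$ consist of the maps obtained by these rules from all sets $F_0\subseteq E$ and all nonnegative integers $k_t$ with $\sum k_t\le2Km$. Then $|\Theta|\le2^m\binom{2Km+m}{m}=2^{O(m\log K)}$. Apply Lemma \ref{lem:threshold} so that every map hits at most $\epsilon m$ items.

With probability at least $\frac12$ there is now a set $F_1$ of size at most $3\epsilon m$ such that $I_b$ lies below $I_t$ for all but $2Km$ edges of $H-F_1$. Looking for such a set requires no comparisons. If there is none, start again. Otherwise decide the remaining edges of $H-F_1$ by Lemma \ref{lem:local}, and add to $F_1$ a smallest set that meets the inverted ones. This adds at most $|F_0|$ items.
\end{proof}

We also use the set maxima theorem of \cite{GKKS}: the largest item in each of $m$ known subsets of $E$ can be found, with no error, using $O(m)$ comparisons in expectation.

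\begin{proof}[Proof of Proposition \ref{prop:basis}]
Let $\mathcal M$ be the matroid and let $\epsilon=1/500$. For a basis $B$, let $H_B$ join every $t\notin B$ to the members of $B$ in its fundamental circuit. For every $B$ and every $U\subseteq E$ such that $H_B[U]$ has a perfect matching, put one such matching in $\mathcal F$. Apply Lemma \ref{lem:matching}. Choose any total order consistent with the answers, and let $B$ be its lightest basis. In that order no edge of $H_B$ is inverted. So every edge that is inverted for the true keys is undetermined.

Take a matching in $H_B$ that maximizes $\sum(u_b-u_t)$ for the true keys. This sum depends only on the vertex set of the matching, so we may take the matching from $\mathcal F$. By maximality, all its edges are inverted and its vertices form a cover. Thus there is a cover of size at most $2\epsilon m$, and Lemma \ref{lem:cover} finds a cover $F$ with $|F|\le m/100$.

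Put $I=B\setminus F$ and $F'=F\setminus B$. If $b\in I$, then every lighter item outside $F'$ is spanned by $B\setminus\{b\}$, since otherwise it would form an uncovered inverted edge with $b$. So the lightest basis $B'$ of $\mathcal M\setminus F'$ consists of $I$ and the lightest basis of $(\mathcal M\setminus F')/I$, a matroid of rank at most $m/100$. Next, the lightest basis of $\mathcal M$ is that of its restriction to $B'\cup F'$. Its complement there is the heaviest basis of the dual of this restriction, which has rank $|F'|\le m/100$. We are left with two problems, each with at most $m$ items and rank at most $m/100$.

Each of them is solved by Karger's sampling method \cite{Ka}. Select every item independently with probability $\frac1{10}$, and recursively find the lightest basis $B_0$ of the selected items. Discard every item that is spanned by lighter members of $B_0$. This costs $O(m)$, by set maxima on the fundamental circuits. Then recurse on the survivors. If we reveal the selection in increasing order of keys, each survivor joins $B_0$ with probability $\frac1{10}$. So the expected number of survivors is $10\,\E|B_0|\le m/10$.

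Altogether we spend $O(m\log\log m)$ and make four recursive calls of expected total size at most $0.4m$. Summing over the levels of the recursion gives the claim.
\end{proof}

\section{Point Location}\label{sec:locate}
We turn to Theorem \ref{thm:locate}. Write $y_t=h_t(x)$, and assume until the last paragraph of this section that no $y_t$ vanishes. Once the signs of $y_s$ and $y_t$ are known, their absolute values are known linear forms in $x$. A test on the keys $u_s=\log|y_s|$ and $u_t=\log|y_t|$ is then a linear query. We set
\[L=\log M,\qquad\Lambda=\frac{ML}{d},\qquad\kappa=2d\cdot2^{L^2},\qquad\Delta=\lceil\log(100d\kappa)\rceil.\]
Note that $\Delta=O(L^2)$, so that $\log\Delta=O(\log\Lambda)$.

The algorithm works in rounds. Let $T\ne\emptyset$ be the set of indices whose signs have not yet been announced. The next three lemmas describe one round.

\subsection{A Stable Basis}
Let $B$ index a set of linearly independent forms, and let $T_B$ be the set of $t\in T$ for which $h_t$ lies in their span. For $t\in T_B$ write $h_t=\sum_{b\in B}\alpha_{tb}h_b$.

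\begin{definition}
An index $t$ is {\em stable} for $B$ if $t\in T_B$ and $|\alpha_{tb}y_b|\le\kappa|y_t|$ for all $b\in B$.
\end{definition}

It is classical that a basis of nearly maximal volume gives small coefficients, see \cite{Kn}. Since our forms are integral, the lightest basis is only a few exchanges away from a basis that serves this purpose.

\begin{lemma}\label{lem:stable}
At cost $O(d\log\log M)$ we can find a set $B$, and the signs of the $y_b$ for $b\in B$, such that with probability at least $\frac34$ at least half of $T$ is stable for $B$.
\end{lemma}
\begin{proof}
Draw a sequence $S$ of $100d$ independent uniform indices from $T$, and query their signs. By Proposition \ref{prop:basis}, find the lightest basis of these forms for the keys $|y_t|$, breaking ties by position. For a basis $B$ of $S$, let $\operatorname{vol}(B)$ be the square root of its Gram determinant, and put
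\[\Phi(B)=\operatorname{vol}(B)\Big/\prod_{b\in B}|y_b|.\]
By integrality and Hadamard's inequality, $1\le\operatorname{vol}(B)\le(\sqrt dM)^d\le2^{2dL}$. Thus the lightest basis maximizes $\Phi$ up to a factor $2^{2dL}$. Replacing $b$ by $t$ multiplies $\Phi$ by $|\alpha_{tb}y_b|/|y_t|$.

Starting from the lightest basis, perform $\lceil50d/L\rceil$ {\em trials}. In a trial, pick a random member $t$ of $S$. Repeatedly split the terms $|\alpha_{tb}y_b|$ into two halves and keep the half with the larger sum. After at most $\lceil\log d\rceil$ queries we have a term that is at least $\frac1{2d}$ of the total. If it exceeds $2^{L^2}|y_t|$, replace its index $b$ by $t$. The trials cost $O(d)$ altogether.

There are at most $2d/L$ replacements, and one occurs whenever $t$ is unstable. Output the basis held just before a uniformly random trial. The expected fraction of $S$ that is unstable for it is at most $\frac1{25}$. With probability at least $0.84$ this fraction is at most $\frac14$.

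We pass from $S$ to $T$ by the sample compression argument \cite{FW}. Fix at most $d$ positions in $S$, and condition on the indices there. Suppose that they form an independent set for which less than half of $T$ is stable. By Hoeffding's inequality, the probability that at least $74d$ of the other members of $S$ are stable is at most $e^{-11.5d}$. There are at most $(100e)^d\le e^{5.7d}$ sets of positions. So, except with probability $e^{-5}$, every basis for which three quarters of $S$ is stable has the required property.
\end{proof}

\subsection{Leading Terms}
Next we split $B$ into blocks, so that every form is dominated by the terms of a single block.

\begin{lemma}\label{lem:leading}
At cost $O(d\log\Lambda)$ we can find, with no error, a partition of $B$ into {\em blocks}, a {\em root} in every block, and for every $t\in T_B$ the following: a block, a form $g_t$ in the span of this block, and a known positive multiple $\varepsilon_t$ of $|y_\rho|$, where $\rho$ is the root of the block. They satisfy
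\[|y_t-g_t(x)|\le\varepsilon_t,\qquad|g_t(x)|\le2^\Delta\varepsilon_t,\qquad\text{and}\qquad|y_t|\ge25\varepsilon_t\ \text{ if $t$ is stable}.\]
\end{lemma}
\begin{proof}
We consider only pairs $(t,b)$ with $\alpha_{tb}\ne0$. Let $v_{tb}=u_b+\log|\alpha_{tb}|$ and $v_t=\max_bv_{tb}$. We first find, for every $t$, an index $b(t)$ attaining this maximum, and a set $N_t$ with
\begin{equation}\label{eq:near}
\{b:v_t-v_{tb}\le\Delta\}\subseteq N_t\subseteq\{b:v_t-v_{tb}\le3\Delta\}.
\end{equation}

Let $R$ be a $\frac1L$-sample of $B$. Put $\theta_t=\max_{b\in R}v_{tb}$, which may be $-\infty$, and $z_{tb}=\theta_t-\log|\alpha_{tb}|$. Apply Lemma \ref{lem:local} twice, to $M^{O(1)}$ tests on $R$. The first application finds indices attaining the $\theta_t$. The second compares all finite differences $z_{tb}-z_{t'b}$ with $0$ and with $\Delta$. This costs $O(|R|L)=O(d+L)=O(d\log\Lambda)$.

Let $W_t$ consist of all $b$ with $v_{tb}>\theta_t$, together with the index attaining $\theta_t$ if there is one. By Observation \ref{obs:sample}, $\E|W_t|=O(L)$ and $\E|W_t|^2=O(L^2)$. For every $b$, locate $u_b$ among the numbers $z_{tb}$ by doubling search from below. This costs $O(d\log\Lambda)$ and reveals all the sets $W_t$. Let $z_b$ be the least $z_{tb}$ that is $\ge u_b$, if there is one, and test whether $z_b-u_b\le\Delta$. Then use Lemma \ref{lem:local} to compare $v_{tb}-v_{tb'}$ with $0$ and with $\Delta$, for all $t$ and all $b,b'\in W_t$. The expected number of these tests is $O(ML^2)$, so by concavity the cost is again $O(d\log\Lambda)$.

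We now know $b(t)$, which can be taken in $W_t$. Put $b\in W_t$ into $N_t$ if $v_t-v_{tb}\le\Delta$. For $b\notin W_t$ we have
\[v_t-v_{tb}=(v_t-\theta_t)+(z_{tb}-z_b)+(z_b-u_b).\]
The three summands are nonnegative, and we know which of them are at most $\Delta$. Put $b$ into $N_t$ if all three are. This gives (\ref{eq:near}).

Join two members of $B$ if they lie in a common $N_t$. The blocks are the components of this graph, with arbitrary roots. For adjacent $b,b'$ we know $u_b-u_{b'}$ to within $3\Delta$. Go down a spanning tree of each block from its root $\rho$, and determine every $u_b-u_\rho$ to within $1$. Given the estimate for the parent of $b$, this takes $O(\log\Delta)$ tests between $b$ and $\rho$.

The estimate for $b(t)$ gives a known multiple $\mu_t$ of $|y_\rho|$ with $\mu_t/2\le2^{v_t}\le2\mu_t$. Set
\[g_t=\sum_{b\in N_t}\alpha_{tb}h_b,\qquad\varepsilon_t=2d\,2^{-\Delta}\mu_t.\]
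There are at most $d$ terms $\alpha_{tb}y_b$. Each has absolute value at most $2\mu_t$, and each omitted one at most $2^{1-\Delta}\mu_t$. This gives the first two inequalities. If $t$ is stable, then $|y_t|\ge\mu_t/(2\kappa)=2^\Delta\varepsilon_t/(4d\kappa)\ge25\varepsilon_t$.
\end{proof}

\subsection{Inferring Signs}
Within a block, all relevant numbers are now measured in a common unit. We measure a sample of them roughly and estimate the others by least squares. The symmetry argument below is the usual one for leverage scores under uniform sampling, see \cite{CLM}.

\begin{lemma}\label{lem:infer}
At cost $O(d\log\Lambda)$ we can announce the signs of some of the $y_t$ so that, with probability at least $1-M^{-9}$, all the announced signs are correct. The expected number of stable indices left unannounced is at most $0.3|T|$. At cost $O(dL)$ the same can be done with no error.
\end{lemma}
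\begin{proof}
We may assume that $T_B\ne\emptyset$. Apply Lemma \ref{lem:leading}. For $t\in T_B$, let $s_t$ be the least of $\varepsilon_t,2\varepsilon_t,\dots,2^\Delta\varepsilon_t$ that is $\ge|g_t(x)|$. Draw independent uniform $t_1,\dots,t_{8d}\in T_B$, and find each $s_{t_i}$ by binary search. Let $\eta=1/(20L)$, and draw independent uniform $\xi_i\in[0,1)$. Another binary search finds
\[\hat g_i=\eta s_{t_i}\left\lfloor\frac{g_{t_i}(x)}{\eta s_{t_i}}+\xi_i\right\rfloor\]
as a multiple of $s_{t_i}$. All this costs $O(d\log(\Delta/\eta))$. Given the sample, the errors $\hat g_i-g_{t_i}(x)$ are independent with mean zero, and the $i$-th ranges over an interval of length $\eta s_{t_i}$.

For $t\in T_B$, choose a representation $g_t=\sum_i\gamma_ig_{t_i}$ that minimizes
\[\sigma_t=\Big(\sum_i\gamma_i^2s_{t_i}^2\Big)^{1/2},\]
and put $Y_t=\sum_i\gamma_i\hat g_i$. If there is no representation, put $\sigma_t=\infty$ and announce nothing. The spans of the blocks are independent, so the best representation uses only samples from the block of $t$. Hence we know $Y_t$, $\sigma_t$ and $\varepsilon_t$ as multiples of the same $|y_\rho|$. Announce the sign of $Y_t$ as that of $y_t$ if
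\[|Y_t|>\sigma_t/8+\varepsilon_t.\]
By Hoeffding's inequality,
\begin{equation}\label{eq:accurate}
|Y_t-g_t(x)|\le\sigma_t/8
\end{equation}
fails with probability at most $2\exp(-1/(32\eta^2))\le M^{-10}$. When it holds, an announced sign is correct. If we take $\eta=1/(64d)$ instead, then (\ref{eq:accurate}) always holds, by the Cauchy--Schwarz inequality.

Suppose that $t$ is stable, that (\ref{eq:accurate}) holds, and that $\sigma_t\le s_t$. Then $|g_t(x)|\ge24\varepsilon_t$, and so $s_t\le2|g_t(x)|$. It follows that $|g_t(x)|>\sigma_t/4+\varepsilon_t$, and the sign of $y_t$ is announced. It remains to show that $\Pr[\sigma_{t_0}>s_{t_0}]\le\frac14$ for an independent uniform $t_0\in T_B$.

Consider the vectors $w_i=g_{t_i}/s_{t_i}$ for $0\le i\le8d$. Let $P$ be the orthogonal projection of $\R^{8d+1}$ onto the space of their linear dependencies. Since $\sum_i(1-P_{ii})\le d$, at most $2d$ indices have $P_{ii}<\frac12$. For any other $i$, the $i$-th column of $P$ gives
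\[w_i=-\sum_{j\ne i}\frac{P_{ji}}{P_{ii}}w_j,\qquad\text{where}\qquad\sum_{j\ne i}\frac{P_{ji}^2}{P_{ii}^2}=\frac{1-P_{ii}}{P_{ii}}\le1.\]
For $i=0$ this says that $\sigma_{t_0}\le s_{t_0}$. By symmetry, it fails with probability at most $2d/(8d+1)<\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locate}]
In each round apply Lemma \ref{lem:stable} and then Lemma \ref{lem:infer}. The expected number of announced signs is at least $\frac34(0.5-0.3)|T|\ge|T|/7$. After $\lceil7\ln(M/d)\rceil$ rounds, at most $d$ indices remain in expectation, and we query them directly. A round costs $O(d\log\Lambda)$, or $O(dL)$ with no error. This gives the two bounds. In the first case the error probability is at most $\lceil7\ln M\rceil M^{-9}\le\frac12M^{-5}$.

Finally, we allow some $h_t(x)$ to vanish. Discard the zero forms, and fix a vector $v$ on which no remaining form vanishes. Run the algorithm on $x+\delta v$ for an infinitesimal $\delta>0$. That is, answer a query $f$ by the sign of $f(x)$, or by that of $f(v)$ if $f(x)=0$. For fixed random choices, every finite part of this run agrees with the run on $x+\delta v$ for all small real $\delta>0$. By Fatou's lemma, the bounds on cost and error carry over. Do the same for $x-\delta v$. Then $h_t(x)=0$ if the two signs of $h_t$ differ, and otherwise $h_t(x)$ has their common sign.
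\end{proof}

\section{Open Questions}
\begin{itemize}
\item Do $O(n^2)$ queries suffice for shortest paths with bounded error? Our proof loses a factor $\log\log n$ in several places. The most serious seems to be Lemma \ref{lem:infer}, where $\Theta(\log\log M)$ bits per sample are used to make all the signs correct simultaneously.
\item Is there a deterministic linear decision tree of depth $o(n^2\log n)$? By part 2 of Theorem \ref{thm:main}, every distribution on inputs admits a correct deterministic tree of average depth $o(n^2\log n)$. So a lower bound of $\Omega(n^2\log n)$ cannot come from a hard distribution.
\item Does allowing errors help for shortest paths? The gap between our two bounds comes entirely from the choice of $\eta$ in Lemma \ref{lem:infer}.
\item The queries in Section \ref{sec:locate} may involve many variables and large coefficients. What can be achieved if we may only compare two sums of boundedly many path weights?
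\item For a graph with $m$ edges, how close can the cost come to the logarithm of its own number of strictly metric path systems? Is this logarithm plus $m$ always sufficient, up to a constant factor?
\end{itemize}

\end{document}
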